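\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\var}{\varphi}
\newcommand{\pd}{\partial}

\title{On small cycles of polynomial automorphisms of $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a polynomial automorphism of $\C^2$ is holomorphically linearizable at an irrationally semi-indifferent fixed point unless every neighborhood of that point contains infinitely many periodic orbits. There is no arithmetic condition on the rotation number, no restriction on the degree, and no smallness condition on the Jacobian.
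\end{abstract}
\maketitle

\section{Introduction}

Our purpose is to solve the small cycles problem at semi-indifferent points of complex H\'enon maps.

\begin{thm}\label{main}
Let $f$ be a polynomial automorphism of $\C^2$ with a fixed point at which the eigenvalues are $\la=e^{2\pi i\alpha}$ and $\mu$, where $\alpha\in\mathbb R\setminus\mathbb Q$ and $|\mu|\ne1$. Suppose that $f$ is not holomorphically linearizable at this point. Then every neighborhood $\mathcal O$ of the point contains infinitely many periodic orbits.

More precisely, let $p_n/q_n$ be the convergents of $\alpha$, and let $\cN$ be the set of $n$ for which $\mathcal O$ contains a whole orbit of exact period $q_n$. Then
\[
\sum_{n\in\cN}\frac{\log q_{n+1}}{q_n}=\infty .
\]
\end{thm}

A fixed point has \emph{small cycles} if each of its neighborhoods contains another periodic orbit. The linear map has no such orbit. Thus $f$ is linearizable at the point if and only if there are no small cycles. Passing to an iterate gives the same criterion at periodic points. In the usual terminology, every semi-Cremer cycle has small cycles.

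The proof runs as follows. We assume that the series converges and show that the formal invariant curve tangent to the neutral direction converges. Let $\rho_n$ be a radius on which its Taylor polynomial of degree less than $q_n$ is under control. We have to sum the losses $\log(\rho_n/\rho_{n+1})$. Section two is local. It shows that, when $n\notin\cN$, the loss is at most $(\log\log q_{n+1})/q_n$ up to a summable error. This bound need not be summable.

In section three we place $f$ in the family $f_t=e^tf$. The pairs $(x,t)$ with $f_t^{q_n}(x)=x$ and $t$ small form a bounded curve, and we consider the component $U$ that bifurcates from the fixed point. Jensen's inequality on $U$ bounds $(\log\log q_{n+1})/q_n$ by the mean expansion rate of the cycles in $\pd U$ with respect to harmonic measure. No information on the degree or the topology of $U$ is needed.

In section four we show that this mean is at most a negative power of $k$ whenever $\rho_n$ is determined by a coefficient of high order $k$. Such a coefficient forces the harmonic measure to concentrate on a tube where $f$ is nearly a rotation times a contraction. Each loss therefore makes the later ones small, and the sum is finite.

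The problem has a long history in one variable. Yoccoz proved that a Cremer fixed point of a quadratic polynomial has small cycles; see \cite{Yo,PM}. P\'erez-Marco \cite{PM}, in his work on a conjecture of Arnol'd, showed that all non-linearizable germs with rotation number $\alpha$ have small cycles if and only if
\begin{equation}\label{PMcond}
\sum_n\frac{\log\log q_{n+1}}{q_n}<\infty .
\end{equation}
Milnor asked whether small cycles always exist for rational maps. This was recently proved by Geyer \cite{Ge}, with the divergent series in the form used above. His theorem rests on the finiteness of the set of singular values, which has no counterpart for H\'enon maps.

In two variables, Lyubich, Radu and Tanase \cite{LRT} considered the problem of periodic orbits accumulating at a semi-Cremer point. They conjugated the dynamics on a center manifold quasiconformally to a germ of $(\C,0)$, which yields small cycles under \eqref{PMcond}. They also showed that a semi-Cremer point of a H\'enon map is a limit of saddle \emph{points}; this gives no control of their orbits. When \eqref{PMcond} fails, the product of one of P\'erez-Marco's germs with a linear contraction shows that Theorem~\ref{main} is false for germs. So a global argument is required.

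Some of our tools are borrowed. The estimates of section two are versions of those of Brjuno and P\'erez-Marco, which we prove in the form needed later. Following the cycle born at a root of unity as a function of the parameter is Ch\'eritat's parabolic explosion \cite{BC}. Green radii, averages of iterates and Harnack's inequality are also used in \cite{Ge}, for planar domains. The new ingredients are Propositions~\ref{jensen} and~\ref{concentration} and the way they are fed back into the induction.

\section{Formal invariant curves and small divisors}

Replacing $f$ by $f^{-1}$ if necessary, we assume $|\mu|<1$. By Friedland and Milnor \cite{FM}, $f$ is polynomially conjugate either to an elementary map or to a composition of maps
\begin{equation}\label{henon}
(x_1,x_2)\mapsto(p(x_1)-cx_2,\,x_1),\qquad \deg p\ge2,\quad c\neq0 .
\end{equation}
An elementary map fixing $0$ has the form $(ax_1+p(x_2),cx_2)$. In our situation exactly one of $|a|,|c|$ equals $1$. Hence $c^k\ne a$ for all $k\geq1$, and a polynomial shear removes $p$. From now on $f$ is a composition of maps \eqref{henon}.

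We use the maximum norm on $\C^2$, the standard basis $e_1,e_2$, and the projections $\pi_1,\pi_2$. Write $D_r=\{z\in\C:|z|<r\}$. After an affine change of coordinates, $\mathcal O$ contains the unit bidisc and
\begin{equation}\label{normal}
f(x)=Ax+H(x),\quad A=\operatorname{diag}(\la,\mu),\quad H=\sum_{|m|\ge2}H_mx^m,\quad \sum|H_m|10^{|m|}\le\sigma .
\end{equation}
Here $\sigma>0$ is small in terms of $|\mu|$, and the constants in $O(\sigma)$ depend only on $|\mu|$. Other constants may depend on $f$, but never on the indices $n$ and $k$. For a map $F$ vanishing at $0$, put $F^{[r]}=r^{-1}F(r\,\cdot)$. Then $f^{[r]}$ satisfies \eqref{normal} for all $0<r\le1$.

The index $n$ is always assumed large, and we abbreviate
\[
q=q_n,\quad q'=q_{n+1},\quad \delta=q^{-1/2},\quad \zeta=e^{2\pi ip_n/q},\quad t_0=2\pi i\Big(\frac{p_n}q-\alpha\Big),\quad L=\log\frac1{|t_0|}.
\]
Thus $e^{t_0}\la=\zeta$. The theory of continued fractions gives
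\begin{equation}\label{cf}
\frac{\pi}{qq'}\le|t_0|\le\frac{2\pi}{qq'},\qquad |\la^j-1|\ge\frac2{q'}\quad(0<j<q'),\qquad \sum_nq_n^{-a}<\infty\quad(a>0).
\end{equation}

For a scalar or vector power series put $\|\sum a_kz^k\|_s=\sum|a_k|s^k$ and $\|\cdot\|=\|\cdot\|_1$. Let $\cA$ be the Banach algebra of scalar series with $\|a\|<\infty$.

\begin{defn}
A series $\var=ze_1+\sum_{k\ge2}\var_kz^k$ is \emph{admissible} if $\sum_{k\geq2} k^2|\var_k|\le2\sigma$.
\end{defn}

In this case $\var/z-e_1$, $\var'-e_1$ and $\var''$ have norm at most $2\sigma$, and $\pi_1\var$ is injective on $\overline{D_1}$.

Since $\la^kI-A$ is invertible for $k\ge2$, there is a unique formal series
\[
\psi=ze_1+\sum_{k\ge2}\psi_kz^k,\qquad f(\psi(z))=\psi(\la z).
\]
Let $\psi^{<N}$ be the sum of its terms of degree less than $N$. Fix $\rho_*\in(0,1/4]$; its value will be chosen in Lemma~\ref{obstacle}. Let $\rho(N)$ be the largest $\rho\le\rho_*$ such that
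\begin{equation}\label{defrho}
|\psi_k|\rho^{k-1}\le\sigma k^{-4},\qquad 2\le k<N .
\end{equation}
Set
\[
\rho_n=\rho(q_n),\qquad \ell_n=\log(\rho_n/\rho_{n+1})\ge0 .
\]
The series $\psi$ converges if $\sum\ell_n<\infty$.

We write $\rho=\rho_n$ and $P=\psi^{<q}$. For $0<s\le1$ the polynomial $P^{[s\rho]}$ is admissible, and
\begin{equation}\label{trunc}
E_s:=f^{[s\rho]}(P^{[s\rho]}(z))-P^{[s\rho]}(\la z)\quad\text{satisfies}\quad \|E_s\|\le\|E_s'\|\le s^{q-1}.
\end{equation}
Indeed, $E_1$ consists of the terms of degree at least $q$ of $H^{[\rho]}(P^{[\rho]})$. So $\|E_1'\|=O(\sigma)$, while $E_s'(z)=E_1'(sz)$.

We shall twice use the following form of the contraction principle. For $|\kappa|=1$ let
\[
\cL_\kappa(v,w)=(v,\ \mu w(z)-w(\kappa z)),
\]
acting on pairs of series, or of truncated series, that are $O(z^2)$. Its inverse has norm at most $C_0=(1-|\mu|)^{-1}$. Suppose that $\|\cF(0)\|\le\eta$ and that $\|D\cF-\cL_\kappa\|\le1/(2C_0)$ on the closed ball of radius $2C_0\eta$. Then $\mathrm{Id}-\cL_\kappa^{-1}\cF$ is a contraction of this ball, so $\cF$ has a zero in it.

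\begin{lemma}\label{step}
Let $0<r_0\le\rho$ and $g=f^{[r_0]}$. Suppose that $\var$ is admissible and that $E=g(\var(z))-\var(\la z)$ satisfies $\|E\|\le\eta:=q^{-3/4}/q'$. Then $\rho_{n+1}\ge r_0e^{-2\delta}$.
\end{lemma}

\begin{proof}
We work in the Banach algebra $\C[z]/(z^{q'})$ with the norm $\|\cdot\|_s$, where $s=e^{-\delta}$. Given $v,w=O(z^2)$, define $u=O(z^2)$ by $\la u(z)-u(\la z)=v$, and put $\xi=z+u$. By \eqref{cf}, $\|u\|_s\le q'\|v\|_s$. Since $\xi(\la z)=\la\xi-v$, the series $\chi=\var(\xi)+we_2$ satisfies $g(\chi(z))-\chi(\la z)=\cF(v,w)$, where
\[
\cF=E(\xi)+\big[\var(\la\xi)-\var(\la\xi-v)\big]+\big[g(\var(\xi)+we_2)-g(\var(\xi))\big]-w(\la z)e_2 .
\]
On the ball of radius $2C_0\eta$, both $\xi$ and $\la\xi-v$ have norm at most $e^{-\delta}+Cq^{-3/4}\le e^{-\delta/2}$. So the substitutions are legitimate.

With $\xi$ held fixed, the derivative of the right side in $(v,w)$ is $\cL_\la+O(\sigma)$. Its derivative in $\xi$ is $O(\eta/\delta)$. Therefore
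\[
D\cF=\cL_\la+O(\sigma)+O(q'\eta/\delta),\qquad q'\eta/\delta=q^{-1/4},
\]
and $\cF$ has a zero in the ball. By formal uniqueness, the corresponding $\chi$ is $\psi^{[r_0]}$ modulo $z^{q'}$. It has norm at most $2$. For $q\le k<q'$ we obtain
\[
|\psi_k|(r_0e^{-2\delta})^{k-1}\le 2e^{-\delta(k-2)}\le\sigma k^{-4}.
\]
For $k<q$ the required inequality follows from $r_0\le\rho$.
\end{proof}

Using \eqref{trunc} with $s^{q-1}=(q')^{-2}$, we get, for all large $n$,
\begin{equation}\label{brjuno}
\ell_n\le 3\,\frac{\log q'}q+2\delta .
\end{equation}
To do better we replace $\la$ by $\zeta$ and absorb the resonant terms into a parameter.

\begin{lemma}\label{explosion}
Let $0<s\le1$ and suppose that $\eta:=s^{q-1}+|t_0|\le q^{-3}$. There are a series $\var=ze_1+O(z^2)$ and a power series $t(z)$ in $z^q$, with $t(0)=t_0$, such that
\begin{equation}\label{cycle}
e^{t(z)}f(\var(z))=\var(\zeta z),
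\end{equation}
$\|(\var-P)^{[s\rho]}\|\le Cq\eta$ and $\|t\|_{s\rho}\le C\eta$.
\end{lemma}

\begin{proof}
We rescale, writing $g=f^{[s\rho]}$ and $\hat P=P^{[s\rho]}$. The error $E=e^{t_0}g(\hat P(z))-\hat P(\zeta z)$ is $O(z^2)$. By \eqref{trunc} and $|e^{t_0}\la^k-\zeta^k|\le k|t_0|$, it satisfies $\|E\|\le\|E'\|\le\eta$.

Each $v\in z^2\cA$ has a unique decomposition
\[
v=\zeta u(z)-u(\zeta z)+\zeta z\,h(z),
\]
where $u$ contains only powers $z^k$ with $k\ge2$ and $k\not\equiv1\bmod q$, and $h$ contains only powers $z^{jq}$ with $j\ge1$. We have $\|u\|\le q\|v\|$, while $h$ and $\zeta u(z)-u(\zeta z)$ have norm at most $\|v\|$. For $v,w\in z^2\cA$ put
\[
\chi=\hat P+u\hat P'+we_2,\qquad \cF(v,w)=e^{t_0+h}g(\chi(z))-\chi(\zeta z).
\]
Differentiating the definition of $E$ gives $e^{t_0}Dg(\hat P)\hat P'=\zeta\hat P'(\zeta z)+E'$. Hence
\begin{align*}
D\cF(0)(v,w)={}&(\zeta u(z)-u(\zeta z))\hat P'(\zeta z)+h\hat P(\zeta z)\\
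&+we^{t_0}Dg(\hat P)e_2-w(\zeta z)e_2+uE'+hE .
\end{align*}
By admissibility, this operator is $\cL_\zeta+O(\sigma)+O(q\eta)$. On the ball of radius $2C_0\eta$ the second derivative of $\cF$ is $O(q^2)$, so $D\cF-D\cF(0)=O(1/q)$ there. Thus $\cF$ has a zero in the ball. We obtain $\var$ and $t$ by scaling back $\chi$ and $t_0+h$.
\end{proof}

\begin{prop}\label{disc}
Suppose that $\log q'\ge q^{1/3}$, and put $r=\rho e^{-2\delta}$. There is a solution $(\var,t)$ of \eqref{cycle} as above, holomorphic near $\overline{D_r}$, with the following properties.
\begin{enumerate}
\item[(i)] $\var^{[r]}$ is admissible, and $\rho^{-1}|\var-P|+|t|+|zt'|\le q^{-4}$ on $\overline{D_r}$.
\item[(ii)] If $n\notin\cN$, then $t$ has no zero in $\overline{D_r}$, and
\begin{equation}\label{loglog}
\ell_n\le\frac{\log(4L)}q+4\delta .
\end{equation}
\item[(iii)] If $\log q'\ge q^2$, then $|\var_k-\psi_k|\rho^{k-1}\le q^{-8}$ for $2\le k<q$.
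\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma~\ref{explosion} with $s=e^{-\delta}$. Then $\eta\le2\exp(-q^{1/3})$, and (i) follows from the Cauchy estimates.

If $t(z)=0$, then $z\neq0$, and the points $\var(\zeta^jz)$ form an orbit of $f$ of exact period $q$ in the unit bidisc. This is excluded when $n\notin\cN$. In that case we may write
\[
\log(t/t_0)=\sum_{j\ge1}c_j(z/r)^{jq}.
\]
The real part is at most $L$ on $D_r$, so $|c_j|\le2L$ by Carath\'eodory's inequality. For $r_0=r(4L)^{-1/q}$ it follows that $\|\log(t/t_0)\|_{r_0}\le1$, and so $\|t\|_{r_0}\le e|t_0|$. Now
\begin{equation}\label{defect}
f(\var(z))-\var(\la z)=(e^{-t(z)}-1)\var(\zeta z)+\var(\zeta z)-\var(\la z).
\end{equation}
Thus the error of $\var^{[r_0]}$ has norm at most $C|t_0|\le q^{-3/4}/q'$, and Lemma~\ref{step} gives \eqref{loglog}.

For (iii), note that the coefficients $\var_k$ with $k<q$ are uniquely determined by the congruence $e^{t_0}f(\var(z))\equiv\var(\zeta z)$ modulo $z^q$. We may therefore estimate them by Lemma~\ref{explosion} with $s=q^{-10}$. Since $|t_0|\le s^{q-1}$, we get
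\[
|\var_k-\psi_k|\rho^{k-1}\le Cqs^{q-k}\le Cq^{-9}.\qedhere
\]
\end{proof}

For the rest of the paper we assume that
\begin{equation}\label{hyp}
\sum_{n\in\cN}\frac{\log q_{n+1}}{q_n}<\infty,
\end{equation}
and we prove that $f$ is linearizable.

\begin{defn}
A large index $n$ is \emph{exceptional} if $n\notin\cN$ and $\log q_{n+1}\ge q_n^2$.
\end{defn}

Suppose that $n\notin\cN$ is large and not exceptional. Then $\ell_n\le5\delta$, by \eqref{brjuno} if $\log q'<q^{1/3}$ and by \eqref{loglog} otherwise. For $n\in\cN$ we use \eqref{brjuno} and \eqref{hyp}. Hence
\begin{equation}\label{ordinary}
\sum_{n\text{ not exceptional}}\ell_n<\infty .
\end{equation}

\section{Curves of periodic points}

We now bound $L$ at an exceptional index in terms of the periodic points of the maps $f_t=e^tf$. We need the usual filtration, uniformly in $t$.

\begin{lemma}\label{bounded}
There are $K\geq1$ and $\tau_0>0$ such that every periodic point $x$ of $f_t$, $|t|<\tau_0$, satisfies $|x|\le K$.
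\end{lemma}

\begin{proof}
Use the coordinates of \eqref{henon}. In them $f_t$ is $f$ followed by an affine map close to the identity. Let $R$ be large. If $2|x_1|\ge\max(|x_2|,R)$, then $y=f(x)$ satisfies $|y_1|\ge4\max(|x_1|,|y_2|)$, because this holds for each factor. The same is true for $f^{-1}$ with the two coordinates exchanged.

Hence, for small $t$, the map $f_t$ sends $\{|x_1|\ge\max(|x_2|,R)\}$ into itself and at least doubles $|x_1|$ there. Likewise $f_t^{-1}$ sends $\{|x_2|\ge\max(|x_1|,R)\}$ into itself and at least doubles $|x_2|$ there. Neither set contains a periodic point.
\end{proof}

Let $n$ be exceptional. Put
\[
F(x,t)=f_t^q(x)-x,\qquad \Gamma=\{(x,t)\in\C^2\times D_{\tau_0}:F(x,t)=0\}.
\]
By Lemma~\ref{bounded}, the projection $t\colon\Gamma\to D_{\tau_0}$ is proper. Its fibers are compact analytic subsets of $\C^2$, hence finite. As $\Gamma$ is defined by two equations, it has pure dimension one. Its normalization $\hat\Gamma$ is a finite branched covering of $D_{\tau_0}$. We regard $x$ and $t$ as functions on $\hat\Gamma$.

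By \eqref{cycle}, the map $z\mapsto(\var(z),t(z))$ of Proposition~\ref{disc} embeds $\overline{D_r}$ in $\Gamma$. It lifts to a closed disc $\Delta\subset\hat\Gamma$, with coordinate $z$ and center $o$. Choose
\[
\tau\in[q^{-3},2q^{-3}]
\]
so that $t$ has no critical value of modulus $\tau$ on $\hat\Gamma$. Let $U$ be the component of $\{|t|<\tau\}\subset\hat\Gamma$ that contains $\Delta$. Then $\overline U$ is a compact Riemann surface with real analytic boundary. The map $\overline U\to\Gamma$ is injective outside a finite set.

The map $(x,t)\mapsto(f_t(x),t)$ lifts to an automorphism $S$ of $\hat\Gamma$, which acts on $\Delta$ by $z\mapsto\zeta z$. So $S$ preserves $U$ and fixes $o$. In particular it preserves the harmonic measure $\omega$ of $U$ at $o$.

Let $G>0$ be the Green function of $U$ with pole $o$. The function $G+\log(|z|/r)$ is harmonic and positive on $\Delta$. We denote its value at $o$ by $\e$. If $y\colon U\to\C^2$ is holomorphic, $|y|\le K$, and $y=cz^k+O(z^{k+1})$ at $o$, then $\log|y|+kG\le\log K$ by the maximum principle. Therefore
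\begin{equation}\label{schwarz}
|c|\,(re^{\e})^k\le K .
\end{equation}
Taking $y=x$, we get $\e\le\log(K/r)$.

\begin{prop}\label{jensen}
For every exceptional $n$,
\[
\log L\le2\int_{\pd U}\log^+\|Df_t^q(x)\|\,d\omega+C\log q+\log(1+\e).
\]
\end{prop}

\begin{proof}
The function $u=\log(\tau/|t|)$ is positive and superharmonic on $U$, and it vanishes on $\pd U$. It is harmonic on $\Delta$ by Proposition~\ref{disc}(ii), and $u(o)=L+\log\tau\ge L/2$. On the circle $|z|=r/2$, Harnack's inequality gives $u\ge L/6$ and $G\le\log2+3\e$. By the minimum principle,
\[
u\ge\kappa G\quad\text{on }U\setminus\{|z|<r/2\},\qquad \kappa:=\frac L{18(1+\e)} .
\]
Comparing normal derivatives, we obtain
\begin{equation}\label{normalder}
\kappa\,|2\pd G|\le|2\pd u|=|dt|/\tau\quad\text{on }\pd U .
\end{equation}

Let $X$ be the holomorphic vector field on $\C^2\times D_{\tau_0}$ defined by
\[
dF_1\wedge dF_2\wedge dh=(Xh)\,dx_1\wedge dx_2\wedge dt
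\]
for all holomorphic $h$. Its local flow preserves $\Gamma$ and lifts to the normalization. So $X$ induces a holomorphic vector field on $\hat\Gamma$. We have
\[
Xt=\det(Df_t^q(x)-I),\qquad Xx_1=\det(\pd_{x_2}F,\pd_tF).
\]
At the point $(\var(z),t(z))$,
\[
\pd_tF=qze_1+O(z^2),\qquad \pd_{x_2}F=(e^{qt_0}\mu^q-1)e_2+O(z).
\]
Thus $X=(cz+O(z^2))\pd_z$ on $\Delta$, where $|c|=q|1-e^{qt_0}\mu^q|\ge1$.

It follows that the function $g=2\pd G(X)$ is holomorphic near $\overline U$, including at $o$, and that $|g(o)|=|c|\geq1$. By subharmonicity and \eqref{normalder},
\[
0\le\int\log|g|\,d\omega\le\int\log|\det(Df_t^q(x)-I)|\,d\omega-\log(\kappa\tau).
\]
We conclude using $|\det(M-I)|\le2(1+\|M\|)^2$.
\end{proof}

A first consequence is that the radii decrease very slowly.

\begin{lemma}\label{slow}
We have $\log(1/\rho(k+1))=O(\log\log k)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Put $y_n=1+\log(1/\rho_n)$, and let $n$ be exceptional. By Lemma~\ref{bounded}, the integral in Proposition~\ref{jensen} is at most $Cq$. Also $\e\le C+y_n$. So \eqref{loglog} gives
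\[
y_{n+1}\le(1+1/q_n)y_n+C .
\]
Together with \eqref{ordinary} and $\sum1/q_n<\infty$, this yields $y_{m+1}\le C(1+\nu_m)$, where $\nu_m$ is the number of exceptional indices $n\le m$. Each of these satisfies $q_{n+1}\ge q_n^2$, so $\nu_m=O(\log\log q_m)$. Finally, $\rho(k+1)\ge\rho_{m+1}$ when $q_m\le k<q_{m+1}$.
\end{proof}

\begin{defn}
An integer $k$ is \emph{extremal for $n$} if $2\le k<q_n$ and $|\psi_k|\rho_n^{k-1}=\sigma k^{-4}$.
\end{defn}

\begin{lemma}\label{green}
Let $n$ be exceptional and let $k$ be extremal for $n$. If $k$ exceeds a constant independent of $n$, then $\rho\ge k^{-1/5}$ and $\e\le3k^{-1/2}$.
\end{lemma}

\begin{proof}
Since $\rho=\rho(k+1)$, the first assertion follows from Lemma~\ref{slow}. The map
\[
y=\frac1q\sum_{j=0}^{q-1}\zeta^{-jk}\,x\circ S^j
\]
is holomorphic on $U$ and bounded by $K$. On $\Delta$ it equals $\var_kz^k+O(z^{k+q})$. By Proposition~\ref{disc}(iii), $|\var_k|\rho^{k-1}\ge\sigma k^{-4}/2$. Hence \eqref{schwarz} gives
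\[
\e\le2\delta+\frac1k\log\frac{2Kk^4}{\sigma\rho}\le3k^{-1/2}.\qedhere
\]
\end{proof}

\section{Concentration of harmonic measure and linearization}

Lemma~\ref{green} says that the Green function of $U$ is small on average on $\pd\Delta$. We shall deduce that, for most points of $\pd U$, the point $x$ lies in a tube only slightly wider than $\var(D_r)$. The theorem will then follow from Proposition~\ref{jensen}.

\subsection{Tubes around almost invariant discs}

Put $\theta=(1+|\mu|)/2$.

\begin{lemma}\label{tube}
Let $0<b\le1$, and let $Q\colon D_b\to\C^2$ be holomorphic with $Q(0)=0$ and $|Q'-e_1|\le3\sigma$. There are holomorphic maps $\Psi\colon D_b\times D_2\to\C^2$ and $\beta\colon D_b\times D_2\to\C$ such that
\begin{gather*}
\Psi(z,0)=Q(z),\qquad\|D\Psi-I\|\le1/2,\qquad|\beta(z,w)|\le\theta|w|,\\
f(\Psi(z,w))=\Psi(\la z,\beta(z,w))+f(Q(z))-Q(\la z).
\end{gather*}
The map $\Psi_0=\Psi(0,\cdot)$ does not depend on $Q$, and $\Psi_0'(0)=e_2$.
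\end{lemma}

\begin{proof}
We use Perron's method. Let $h(z,y)=H(Q(z)+y)-H(Q(z))$. For $|y|\le3$, both $h$ and $\pd_zh$ are $O(\sigma|y|)$, and $D_yh=O(\sigma)$. A sequence $(y^j)_{j\geq0}$ with $\sup_j\theta^{-j}|y^j|\le3$ satisfies
\[
y^{j+1}=Ay^j+h(\la^jz,y^j),\qquad\pi_2y^0=w
\]
if and only if
\[
\pi_1y^j=-\sum_{i\ge j}\la^{j-i-1}\pi_1h(\la^iz,y^i),\qquad
\pi_2y^j=\mu^jw+\sum_{i<j}\mu^{j-i-1}\pi_2h(\la^iz,y^i).
\]
The right sides define a contraction of this ball of sequences, with ratio $O(\sigma)$ and with $z$-derivative $O(\sigma)$. Its fixed point is holomorphic in $(z,w)$. It differs from $(\mu^jwe_2)_j$ by a term of norm $O(\sigma|w|)$ whose first derivatives are $O(\sigma)$.

Put $\Psi=Q(z)+y^0$ and $\beta=\pi_2y^1$. Then $f(\Psi)=f(Q(z))+y^1$. The shifted sequence is the fixed point for $(\la z,\beta)$, which gives the functional equation. The last assertion holds because $h(0,y)=H(y)$.
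\end{proof}

The map $\Psi$ is injective. We call its image the \emph{tube of $Q$} and write $(Z,W)=\Psi^{-1}$. These coordinates are $2$-Lipschitz. If $(Z,W)(x)$ is at distance $d$ from the boundary of $D_b\times D_2$, then the tube contains the ball of radius $d/2$ about $x$.

Suppose that $f(Q(z))-Q(\la z)=O(\eta)$ on $D_b$ and that $t=O(\eta)$, with $\eta$ small. Induction on $j$ then shows that $f_t^j(x)$ is in the tube and
\begin{equation}\label{drift}
|Z(f_t^jx)-\la^jZ(x)|\le Cj\eta,\qquad |W(f_t^jx)|\le\theta^j|W(x)|+C\eta,
\end{equation}
provided $|Z(x)|<b-Cj\eta$ and $|W(x)|\le3/2$.

The next lemma fixes $\rho_*$. It uses only Lemmas~\ref{bounded} and~\ref{tube}, neither of which involves $\rho_*$.

\begin{lemma}\label{obstacle}
If $\rho_*$ and $\tau_0$ are small enough, there is a closed disc $D_*\subset D_{1/2}$ of positive radius with the following property. For every $Q$ as in Lemma~\ref{tube} with $b\le2\rho_*$, no periodic point $x$ of $f_t$, $|t|<\tau_0$, in the tube of $Q$ has $W(x)\in D_*$.
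\end{lemma}

\begin{proof}
The derivative of $f^{-m}\circ\Psi_0$ at $0$ is $\mu^{-m}e_2$. By Cauchy's estimate, there are $m$ and $w_*\in D_{1/4}$ with $|f^{-m}(\Psi_0(w_*))|>K$. Then $|f_t^{-m}(x)|>K$ for $x$ near $\Psi_0(w_*)$ and $t$ near $0$. Such an $x$ is not periodic, by Lemma~\ref{bounded}. It remains to note that
\[
|\Psi(z,w)-\Psi_0(w_*)|\le2\max(|z|,|w-w_*|).\qedhere
\]
\end{proof}

\subsection{Harmonic measure on $\pd U$}

Throughout this subsection $n$ is exceptional, and $k$ is extremal for $n$ and larger than a constant independent of $n$. Put
\[
J=\lfloor k^{1/4}\rfloor,\qquad \eta=\rho J^{-3},\qquad Q=\psi^{<J},\qquad b=\rho e^{1/J}.
\]
By Lemma~\ref{green},
\begin{equation}\label{sizes}
\rho\ge1/J,\qquad \e\le3J^{-2},\qquad q\tau\le1/q\le J^{-4}\le\eta .
\end{equation}

The advantage of the short truncation $Q$ is that it is under control on a disc larger than $D_\rho$. By \eqref{defrho}, $|Q'-e_1|\le3\sigma$ on $D_b$, and $\|P-Q\|_\rho\le\eta$. The error $E=f(Q(z))-Q(\la z)$ consists of the terms of degree at least $J$ of $H(Q)$. Its degree is at most $J\deg f<q$. For $J\le j<q$, the coefficient of $z^j$ in $H(P)$ is $(\la^jI-A)\psi_j$. Also $\|H(P)-H(Q)\|_\rho\le C\eta$. Hence $\|E\|_\rho\le C\eta$, and
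\[
\|E\|_b\le e^{\deg f}\|E\|_\rho=O(\eta).
\]
So \eqref{drift} holds in the tube of $Q$ for $|t|\le\tau$.

From now on $(Z,W)$ are the coordinates of this tube. Proposition~\ref{disc}(i) gives $|\var-Q|\le C\eta$ on $\overline{D_r}$. Thus
\begin{equation}\label{ondisc}
Z(\var(z))=z+O(\eta),\qquad W(\var(z))=O(\eta),\qquad|z|\le r .
\end{equation}
Set
\[
r_-=r(1-J^{-2}),\qquad r_+=\rho e^{1/(2J)},\qquad \cR=\{|Z|<r_+,\ |W|<1\}.
\]
Note that $r-r_-\ge J\eta/2$, and that $r_+-r$ and $b-r_+$ are both at least $\rho/(2J)$.

We first show that $\Gamma$ has only one sheet over the circle $|Z|=r_-$.

\begin{lemma}\label{barrier}
Let $(x,t)\in\Gamma$ with $|t|\le\tau$, $x\in\cR$ and $|Z(x)|=r_-$. Then $(x,t)=(\var(z),t(z))$ for some $z\in D_r$.
\end{lemma}

\begin{proof}
By \eqref{cycle}, it suffices to prove the conclusion for one point of the $f_t$-orbit of $x$. Replace $x$ by $f_t^j(x)$ with $j=\lfloor\sqrt J\rfloor$, so that $\theta^j\le\eta$. By \eqref{drift}, $x$ is now within $C\eta$ of a point $\var(z')$ with $|z'|=r_-+O(\sqrt J\eta)$.

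Thus $x$ lies in the tube of $\var|_{D_r}$, and its first coordinate in that tube has modulus at most $r-J\eta/4$. By \eqref{defect}, the estimates \eqref{drift} hold in that tube with $\tau$ in place of $\eta$. Since $q\tau\le\eta$, they apply for $0\le j\le q$. As $x=f_t^q(x)$, the second coordinate of $x$ in that tube is $O(\theta^q+\tau)=O(\tau)$. Consequently there is $z$, with $r/2<|z|<r$, such that $\pi_1\var(z)=\pi_1x$ and
\[
d_j:=f_t^j(x)-\var(z_j)=O(q\tau),\qquad z_j:=\zeta^jz,\quad 0\le j\le q .
\]

Let $M=\max_j|d_j|$, $\tilde t=t(z)$ and $s=(e^{t-\tilde t}-1)z$. Taylor's formula gives
\[
d_{j+1}=Df_{\tilde t}(\var(z_j))\,d_j+\zeta^{j+1}s\,\frac{\var(z_{j+1})}{z_{j+1}}+O(q\tau M).
\]
Differentiating \eqref{cycle} and using Proposition~\ref{disc}(i), we get
\[
Df_{\tilde t}(\var(z_j))\,\var'(z_j)=\zeta\var'(z_{j+1})+O(\tau).
\]
Write $d_j=a_j\var'(z_j)+b_je_2$. Then $a_0=a_q=0$, $b_0=b_q$, and
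\begin{align*}
a_{j+1}&=\zeta a_j+\zeta^{j+1}s+O(\sigma)(|s|+|b_j|)+O(q\tau M),\\
b_{j+1}&=\mu b_j+O(\sigma)(|s|+|b_j|)+O(q\tau M).
\end{align*}
The second relation gives $\max_j|b_j|\le O(\sigma)|s|+Cq\tau M$. Multiply the first by $\zeta^{-j-1}$ and sum over $0\le j<q$. The terms $a_j$ cancel, leaving
\[
|s|\le O(\sigma)|s|+Cq\tau M .
\]
Hence $s$ and all $b_j$ are $O(q\tau M)$, and then all $a_j$ are $O(q^2\tau M)$. Thus $M\le CM/q$. This forces $M=0$ and $s=0$, that is, $x=\var(z)$ and $t=t(z)$.
\end{proof}

\begin{prop}\label{concentration}
The subset of $\pd U$ where $x\notin\cR$ has $\omega$-measure at most $C/J$.
\end{prop}

\begin{proof}
Let $V$ be the component containing $o$ of the open subset of $U$ where $x\in\cR$. We regard $Z$ and $W$ as holomorphic functions near $\overline V$. By \eqref{ondisc}, we have $\Delta\subset V$ and $|Z|>r_-$ on $\pd\Delta$. By Rouch\'e's theorem, the only zero of $Z$ in $\Delta$ is $o$, where $dZ/dz=1$.

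We claim that $|Z|>r_-$ on $V\setminus\Delta$. This set is connected and $Z$ is an open map. So if the claim failed, we would have $|Z|=r_-$ at infinitely many points of $V\setminus\Delta$. By Lemma~\ref{barrier}, each of them would have the same image in $\Gamma$ as a point of $\Delta$. This is impossible, since $\overline U\to\Gamma$ is injective outside a finite set.

It follows that
\[
h_1=G+\log(|Z|/r_-)
\]
is harmonic on $V$, continuous on $\overline V$, and non-negative on $\pd V$. Moreover $h_1\ge1/(2J)$ where $|Z|=r_+$. By \eqref{sizes},
\[
h_1(o)=\e+\log(r/r_-)\le5J^{-2}.
\]

Let $B$ be Brownian motion on $U$, started at $o$ and stopped at $\pd U$. Its endpoint has law $\omega$. Let $T$ be its exit time from $V$. Put $a=(1+\theta)/2$, and consider the events
\begin{gather*}
\mathcal E_1=\{|Z(B_T)|=r_+\},\qquad \mathcal E_2=\{|W(B_T)|=1\},\\
\mathcal E_3=\{|W(B_s)|=a\text{ for some }s\le T\}.
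\end{gather*}
Outside $\mathcal E_1\cup\mathcal E_2$ we have $B_T\in\pd U$, and $x\in\cR$ along the whole path. So it suffices to bound $p=\mathbb P(\mathcal E_1\cup\mathcal E_2)$. The mean value property of $h_1$ gives
\begin{equation}\label{p1}
\mathbb P(\mathcal E_1)\le10/J .
\end{equation}

Next, let $h_2$ be the harmonic function on $D_1\setminus D_*$ with boundary values $1$ on $\pd D_1$ and $0$ on $\pd D_*$. On the circle $|w|=a$ it is at most $1-c$, where $c>0$ is independent of $n$ and $k$. By Lemma~\ref{obstacle}, $W$ omits $D_*$ on $\overline V$. So $h_2\circ W$ is a non-negative harmonic function on $V$, continuous on $\overline V$. Since $W(o)=0$, we have $\mathcal E_2\subset\mathcal E_3$. The strong Markov property, applied at the first time that $|W|=a$, yields
\begin{equation}\label{p2}
\mathbb P(\mathcal E_2)\le(1-c)\,\mathbb P(\mathcal E_3).
\end{equation}

Finally we use the symmetry $S$. By conformal invariance, $S(B)$ has the same law as $B$ up to a change of time. Suppose that $B\notin\mathcal E_1\cup\mathcal E_2$. Then \eqref{drift} shows that $|W|\le\theta+C\eta<a$ along the whole path $S(B)$. Thus $S(B)\notin\mathcal E_3$. Therefore
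\begin{equation}\label{p3}
\mathbb P(\mathcal E_3)\le p .
\end{equation}
Combining \eqref{p1}--\eqref{p3}, we find $p\le10/J+(1-c)p$. Hence $p\le10/(cJ)$.
\end{proof}

\begin{prop}\label{gain}
There is $k_0$ such that $\ell_n\le k^{-1/5}$ whenever $n$ is exceptional and $k\ge k_0$ is extremal for $n$.
\end{prop}

\begin{proof}
Let $x\in\cR$. On the ball of radius $\rho/(10J)$ about $x$ we have $|Z|<b-\rho/(4J)$ and $|W|<3/2$. Since $J\eta=\rho J^{-2}$, the estimates \eqref{drift} show that $f_t^J$ maps this ball into the tube when $|t|\leq\tau$. The tube is uniformly bounded. By Cauchy's estimate,
\[
\|Df_t^J(x)\|\le CJ/\rho\le CJ^2 .
\]
At the points of $\pd U$ where $x\notin\cR$, Lemma~\ref{bounded} gives $\|Df_t^J(x)\|\le C^J$. By Proposition~\ref{concentration},
\[
\int\log^+\|Df_t^J(x)\|\,d\omega\le C\log J .
\]
Cut an orbit of length $q$ into blocks of length $J$ and a remainder. Since $\omega$ is $S$-invariant,
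\[
\int\log^+\|Df_t^q(x)\|\,d\omega\le Cq\,\frac{\log J}J+CJ .
\]
Proposition~\ref{jensen} and \eqref{loglog} now give
\[
\ell_n\le C\Big(\frac{\log J}J+\frac{J+\log q}q+q^{-1/2}\Big).
\]
As $J=\lfloor k^{1/4}\rfloor$ and $k<q$, this is at most $k^{-1/5}$ for large $k$.
\end{proof}

\subsection{Summation of the losses}

We can now finish the proof of Theorem~\ref{main}. Let $n_1<n_2<\cdots$ be the exceptional indices with $\ell_n>0$. For $i\ge2$ we have
\[
\rho_{n_i}\le\rho_{n_{i-1}+1}<\rho_{n_{i-1}}\le\rho_* .
\]
Since $\rho_{n_i}<\rho_*$, some $k$ is extremal for $n_i$. Since $\rho_{n_i}<\rho_{n_{i-1}}$, this $k$ is at least $q_{n_{i-1}}$. By Proposition~\ref{gain},
\[
\ell_{n_i}\le q_{n_{i-1}}^{-1/5}
\]
for all but finitely many $i$. With \eqref{cf} and \eqref{ordinary}, we get $\sum_n\ell_n<\infty$. Hence $\psi$ converges.

The passage from an invariant disc to a linearization is standard; compare \cite{LRT}. The local chart
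\[
(z,w)\mapsto\psi(z)+\frac{w}{\pi_1\psi'(z)}\,e_2
\]
is tangent to the identity and has Jacobian $1$. Since $f$ has constant Jacobian $\la\mu$, it takes the form
\[
(z,w)\mapsto(\la z+O(w),\ \mu w+O(w^2))
\]
in this chart. An orbit $(z_j,w_j)$ that starts near $0$ stays near $0$ and satisfies $|w_j|\le\theta^j|w_0|$. So the maps $(z_0,w_0)\mapsto(\la^{-j}z_j,\mu^{-j}w_j)$ converge uniformly near $0$. Their limit is tangent to the identity and conjugates $f$ to $A$.

We have shown that \eqref{hyp} implies that $f$ is linearizable, which proves Theorem~\ref{main}.\qed

\begin{remark}
Theorem~\ref{main} identifies the obstruction to linearization, but it does not say for which $\alpha$ the obstruction occurs. The Brjuno condition is now known to be necessary for polynomials \cite{DLZ} and for rational maps \cite{Ge}. Its necessity for dissipative H\'enon maps, suggested in \cite{DLZ}, is not addressed here. Nor does the proof determine whether the small cycles are saddles.
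\end{remark}

\begin{thebibliography}{DLZ26}

\bibitem[BC04]{BC}
X.~Buff and A.~Ch\'eritat, \emph{Upper bound for the size of quadratic Siegel disks}, Invent. Math. \textbf{156} (2004), 1--24.

\bibitem[DLZ26]{DLZ}
D.~Dudko, Y.~Luo and R.~Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[FM89]{FM}
S.~Friedland and J.~Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems \textbf{9} (1989), 67--99.

\bibitem[Gey26]{Ge}
L.~Geyer, \emph{Brjuno optimality and small cycles for rational maps and meromorphic functions of finite type}, arXiv:2612.29380.

\bibitem[LRT20]{LRT}
M.~Lyubich, R.~Radu and R.~Tanase, \emph{Hedgehogs in higher dimensions and their applications}, Ast\'erisque \textbf{416} (2020); arXiv:1611.09840.

\bibitem[PM93]{PM}
R.~P\'erez-Marco, \emph{Sur les dynamiques holomorphes non lin\'earisables et une conjecture de V.~I.~Arnold}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{26} (1993), 565--644.

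\bibitem[Yoc95]{Yo}
J.-C.~Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque \textbf{231} (1995), 3--88.

\end{thebibliography}
\end{document}
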